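\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\GM}{\mathcal{GM}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Nm}{Nm}
\numberwithin{equation}{section}

\title{Rational Gushel--Mukai fourfolds of discriminant 16}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Gushel--Mukai fourfold of discriminant $16$ is rational whenever its Kuznetsov component is the derived category of a K3 surface. This gives infinitely many families of rational Gushel--Mukai fourfolds, each of codimension two in moduli. In infinitely many of them the very general member has no \emph{associated K3 surface} in the sense of Debarre, Iliev and Manivel. The Hodge-theoretic form of the rationality conjecture is therefore false.
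\end{abstract}

\maketitle

\section*{Introduction}
Gushel--Mukai (GM) fourfolds are the smooth complex prime Fano fourfolds of degree $10$ and index $2$. They depend on $24$ moduli, and a general one is cut out in $\GG(1,4)\subset\PP^9$ by a hyperplane and a quadric. Those with an extra Hodge class form hypersurfaces $\GM_d$, indexed by a discriminant $d\equiv0,2,4\pmod 8$ (see \cite{DIM}). Call $d$ \emph{admissible} if it is divisible neither by $8$ nor by a prime congruent to $3$ modulo $4$. A fourfold has an \emph{associated K3 surface} in the sense of \cite{DIM} when it lies in $\GM_d$ for an admissible $d$.

The fourfolds in $\GM_{10}$ are rational by \cite{DIM}, and Hoff and Staglian\`o \cite{HS} proved the same for $\GM_{20}$. Staglian\`o then found further rational families in $\GM_{26}$ and $\GM_{34}$ (see \cite{St1,St2}). These results support the conjecture, stated in \cite{HS,St2}, that a GM fourfold is rational exactly when it has an associated K3 surface. There is also a weaker, categorical condition, due to Kuznetsov and Perry \cite{KP}: the Kuznetsov component $\mathcal A_X$ should be equivalent to the derived category of a K3 surface. Pertusi \cite{Pe} observed that the two conditions differ at the level of lattices.

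In Theorem~\ref{main} we show that the categorical condition implies rationality on the whole hypersurface $\GM_{16}$, with no generality assumption. In Theorem~\ref{families} we deduce that every $\GM_d$ with $d$ large contains a $22$-dimensional family of rational fourfolds. When $8$ divides $d$, the very general member of our family has no admissible discriminant at all, which disproves the ``only if'' part of the conjecture above. We do not treat the converse of Theorem~\ref{main}, and we obtain no new hypersurface consisting of rational fourfolds. For obstructions to the rationality of GM fourfolds, see \cite{BMP,Fa}; for cubic fourfolds, see \cite{Gu,OAI}.

The closest precedents concern cubic fourfolds. Countably many rational families were found in discriminant $18$ by means of sextic del Pezzo fibrations in \cite{AHTVA}, and in discriminant $24$ in \cite{Ha}. Cubics containing a plane are treated completely in \cite{Si}. The idea of comparing fourfolds of different kinds that share a twisted K3 surface appears, for quadric bundles, in \cite{GvG,JMM}.

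We attach a birational class of sextic del Pezzo fibrations to each pointed quartic surface with a Brauer class of order two. There are three deformation types of such classes, and we realize all three by pencils of skew-Hermitian forms. The first type gives $\GM_{16}$, and the second gives rational fourfolds. For the third type, a flop produces a second fibration, attached to another twisted quartic. On a special quartic one Brauer class can belong to several types, and this yields the theorem.

\section{Generalities on Gushel--Mukai fourfolds and quartic surfaces}\label{gen}
Integral cohomology is taken modulo torsion, and Tate twists are omitted. We write $T(\cdot)$ for the transcendental lattice in middle cohomology and $\sim$ for birational equivalence.

Let $X$ be a GM fourfold. The unimodular lattice $H^4(X,\ZZ)$ contains the orthogonal classes $\sigma'=\sigma_{1,1}$ and $\sigma''=\sigma_2-\sigma_{1,1}$, both of square $2$. Their complement is the vanishing lattice $H_{\rm van}\simeq E_8^2\oplus U^2\oplus\langle2\rangle^2$. If a Hodge class $x$ has projection $x_0\ne0$ to $H_{\rm van}^\vee$, then $\langle\sigma',\sigma'',x\rangle$ has discriminant $d=4x_0^2$. Moreover $d\equiv0,2,4\pmod 8$ according as none, one or both of $x\sigma'$, $x\sigma''$ are odd. One writes $X\in\GM_d$ if there is such a lattice which is primitive. For $d=16$ the lattice is
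\[K_{16}=\langle\sigma'\rangle\oplus\langle\sigma''\rangle\oplus\langle\tau\rangle,\qquad \tau^2=4 .\]
We use the following facts (see \cite{DIM,DK1,DK2} and the survey \cite{De}).
\begin{itemize}
\item The period map is a submersion to a $20$-dimensional variety, with $4$-dimensional fibres. The divisor $\mathcal D_{16}$ of periods of discriminant $16$ is irreducible. The discriminants $2,4,8$ do not occur.
\item Ordinary GM fourfolds with the same period point are birational.
\item Every member of $\GM_{10}$ is rational (by \cite{DIM} and \cite{KT}).
\end{itemize}

The Mukai lattice of $\mathcal A_X$ is even and unimodular of signature $(4,20)$. It contains orthogonal algebraic classes $\lambda_1,\lambda_2$ of square $2$, whose complement is $H_{\rm van}$ with the opposite sign (see \cite{KP,Pe}). Let $N(X)$ be its algebraic part. Thus $N(X)/\langle\lambda_1,\lambda_2\rangle$ is the group of Hodge vectors in $H_{\rm van}^\vee$. We consider the condition
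\begin{equation}\label{star}
\text{there are $\nu,\nu'\in N(X)$ with $\nu^2\equiv0\pmod 4$ and $\nu\nu'$ odd.}\tag{$*$}
\end{equation}
It holds if $N(X)$ contains $U$. This is the case if $\mathcal A_X$ is the derived category of a K3 surface, and also if $X$ has an associated K3 surface (see \cite{Pe,PPZ}). Condition \eqref{star} says that the quadratic space $(N(X)/2,\ \nu^2/2)$ over $\FF_2$ contains a hyperbolic plane.

\begin{lemma}\label{span}
A quadratic space $(M,q)$ over $\FF_2$ containing a hyperbolic plane is spanned by its isotropic vectors outside the radical of the bilinear form.
\end{lemma}
\begin{proof}
Take an isotropic basis $a,b$ of the plane, together with the vectors $m+a+q(m)b$ for $m\in\langle a,b\rangle^\perp$.
\end{proof}

A \emph{twisted quartic} $(S,o,\beta)$ consists of a smooth quartic surface $S\subset\PP^3$ without lines, a point $o\in S$ and a class $\beta\in H^2(S,\FF_2)$. We write $\alpha\in\Br(S)$ for the image of $\beta$, and $H$ for the hyperplane class. Put
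\[\Lambda=H^\perp\subset H^2(S,\ZZ),\qquad\Lambda_\beta=\ker(\beta:\Lambda\to\FF_2),\qquad T(S,\alpha)=T(S)\cap\Lambda_\beta .\]
Then $\alpha=0$ if and only if $T(S,\alpha)=T(S)$, if and only if $\beta\in\NS(S)/2$. By the surjectivity of the period map and Saint-Donat's theorem, a period point of $\Lambda$ belongs to a smooth quartic without lines exactly when
\begin{equation}\label{good}
\Lambda^\vee\text{ contains no Hodge vector of square }-\tfrac14,\ -1,\ -2\text{ or }-\tfrac94 .
\end{equation}

A class $\beta\ne0,H$ has one of three \emph{types}. It is \emph{odd} if $\beta H=1$. Otherwise it is \emph{even isotropic} or \emph{even anisotropic}, according to the parity of $\beta^2/2$. By Eichler's criterion the monodromy is transitive on the classes of each type modulo $H$, so each type gives an irreducible family. The discriminant group of $\Lambda_\beta$ has order $16$, and it is cyclic for odd $\beta$ (see \cite[Section~9]{vG}).

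\section{Fibrations in sextic del Pezzo surfaces}\label{dp}
Let $D$ be a sextic del Pezzo surface over a field $k$ of characteristic zero. Its two nets of twisted cubics define an \'etale quadratic algebra $k_2$ and a $3$-torsion class in $\Br(k_2)$. Its three pencils of conics define an \'etale cubic algebra $k_3$ and a $2$-torsion class $\alpha\in\Br(k_3)$. By \cite{Bl}, these data determine $D$. They all occur, provided that both classes have trivial corestriction and are split by $k_2\otimes k_3$. If both classes vanish, then $D$ has a point and is rational over $k$.

We say that $D$ \emph{belongs to} $(k_3,\alpha)$ if the class in $\Br(k_2)$ vanishes. This is so when $D$ has a zero-cycle of degree $2$. The following lemma is a known consequence of Iskovskikh's links (compare \cite{KY}).

\begin{lemma}\label{link}
Two surfaces $D,D'$ belonging to $(k_3,\alpha)$ are birational over $k$.
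\end{lemma}
\begin{proof}
The surface $D$ becomes rational over the quadratic algebra $k_2'$ of $D'$. Blow up a general $k_2'$-point of $D$, with geometric exceptional curves $E_1,E_2$. If $c,c'$ are the two cubic classes, then $c-E_1-E_2$ and $c'-E_1-E_2$ are disjoint lines on the resulting quartic del Pezzo surface. Contract them. We get a sextic del Pezzo surface with a zero-cycle of degree $2$. Its cubic classes are $-K_D-E_1-E_2-E_j$, and its conic classes are $-K_D-E_1-E_2-f_i$, where the $f_i$ are those of $D$. It therefore has the same data as $D'$.
\end{proof}

Let $(S,o,\beta)$ be a twisted quartic, let $Z$ be the blow-up of $S$ at $o$, and let $e$ be the exceptional curve. Projection from $o$ is a finite triple cover $Z\to\PP^2$. We denote by $h$ the class of a line and all its pullbacks, so $h=H-e$ on $Z$. Put $k=\CC(\PP^2)$ and $k_3=\CC(Z)$.

The corestriction of $\alpha$ lies in $\Br(\PP^2)=0$, and $\alpha$ is the class of a quaternion algebra over $k_3$ by \cite{dJ}. For a pure quaternion $\theta$, the condition $\theta^2\in k$ consists of two quadratic equations in nine variables over the $C_2$-field $k$. It has a nonzero solution, so a quadratic extension of $k$ splits $\alpha$. Hence some surface over $k$ belongs to $(k_3,\alpha)$. We denote by
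\[W(S,o,\beta)\]
the birational class of the corresponding fourfold. By Lemma~\ref{link}, it depends only on $(S,o,\alpha)$. It is rational if $\alpha=0$.

\begin{proposition}\label{spec}
Let $(W_b)$ and $(W'_b)$ be two families over a variety $B$. Assume that each is either a smooth projective family of fourfolds, or is attached to an algebraic family of twisted quartics. Then $\{b:W_b\sim W'_b\}$ is a countable union of closed subvarieties.
\end{proposition}
\begin{proof}
By spreading out, this set is a countable union of constructible sets. We may therefore assume that $(B,0)$ is a smooth pointed curve, and that the generic members are defined and birational over $\CC(B)$. It suffices to show that the Kontsevich--Tschinkel specialization of the generic member of $(W_b)$ is $[W_0]$. For a smooth family this is immediate, so consider a family of twisted quartics. After a base change, we have a finite triple cover $\mathcal Z\to\PP^2\times B$, a class $\alpha\in\Br(\mathcal Z)$, and a projective morphism $\mathcal W\to\PP^2\times B$ whose generic fibre belongs to $(\CC(\mathcal Z),\alpha)$.

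Choose $\mathcal W$ smooth, with fibre over $0$ supported on a simple normal crossing divisor $\bigcup D_i$. Consider
\[\partial=\sum_{I\ne\emptyset}(-1)^{|I|-1}\Big[\bigcap_{i\in I}D_i\times\mathbb A^{|I|-1}\to\PP^2\Big]\]
in the free abelian group on birational classes of fourfolds over $\PP^2$. By \cite{KT}, such a sum is invariant under proper birational modifications of $\mathcal W$, whether or not $\mathcal W$ is complete. Forgetting the maps to $\PP^2$ gives the specialization.

Write $\partial=\sum\partial_y$, where $y$ runs over the scheme points of $\PP^2$, and $\partial_y$ collects the terms whose generic point maps to $y$. The formula shows that $\partial_y$ can be computed on any \'etale neighbourhood $U$ of $(y,0)$ with trivial residue field extension.

Suppose $y$ is not the generic point. The residue fields of $\mathcal Z$ over $y$ have trivial Brauer group by Tsen's theorem, so $\alpha$ vanishes over the henselization at $y$. For a suitable $U$, the variety $\mathcal W_U$ is then birational over $U$ to $\PP^2\times U$. Hence $\partial_y=0$.

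Suppose $y$ is the generic point, and let $D$ be a surface over $\CC(\PP^2)$ defining $W_0$. Over the henselization at $y$, the cover is \'etale, and the cover and $\alpha$ are determined by their reductions. By Lemma~\ref{link}, we may replace $\mathcal W$ there by the constant family with fibre $D$. Hence $\partial_y=[W_0]$.
\end{proof}

\begin{corollary}\label{spread}
Let $B$ be smooth and irreducible, let $(W_b)$ be as above, and let $\mathcal T$ be a polarized variation of integral Hodge structure on $B$. Suppose that for very general $b$ there is a twisted quartic with $W_b\sim W(S,o,\beta)$, together with a Hodge isometry $\mathcal T_b\simeq\Lambda_\beta$.

Then one of these isometries, transported along paths, has the following property. Whenever the resulting period point at $b$ satisfies \eqref{good}, we have $W_b\sim W(S,o,\beta)$ for the corresponding pair $(S,\beta)$ and some $o\in S$.
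\end{corollary}
\begin{proof}
On the universal cover of $B$ there are only countably many such identifications, so one of them works on a non-meagre set. Pass to a finite \'etale cover of $B$ and remove the locus where \eqref{good} fails. By the Torelli theorem and Borel's algebraicity theorem, the identification defines an algebraic family $\mathcal S\to B$ of pairs $(S,\beta)$. Apply Proposition~\ref{spec} over $\mathcal S$. As $\mathcal S\to B$ is proper, the points $b$ with the required property form a countable union of closed subvarieties. This union is non-meagre, hence all of $B$.
\end{proof}

\begin{proposition}\label{hodge}
Let $V$ be a smooth projective fourfold with $h^{3,1}=1$. Let $V\to\PP^2$ be a morphism whose generic fibre belongs to the pair $(\CC(Z),\alpha)$ of a twisted quartic. Then there is a Hodge anti-isometry $\gamma:T(S)_\QQ\to T(V)_\QQ$ taking $T(S,\alpha)$ onto $T(V)$. For $t\in T(S)\setminus T(S,\alpha)$, the class $\gamma(t)+\frac12h^2$ is integral.
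\end{proposition}
\begin{proof}
The conic over $\CC(Z)$ which parametrizes conics in the fibres extends to a smooth conic bundle $\rho:P\to Z$. Let $\mathcal C\subset P\times V$ be the closure of the universal curve. Put $\zeta=\frac12c_1(T_{P/Z})$ and $\gamma(t)=\mathcal C_*(\zeta\cdot\rho^*t)$.

This map is induced by a cycle on $Z\times_{\PP^2}V$ whose restrictions to a general fibre are the conic classes $f_i$. Hence $\gamma^t\gamma$ is induced by a $2$-cycle on the surface $Z\times_{\PP^2}Z$, with multiplicities $f_if_j=1-\delta_{ij}$. The whole fibre product acts through $H^2(\PP^2)$, so
\begin{equation}\label{adj}
\gamma^t\gamma=-1\quad\text{on }T(S)_\QQ .
\end{equation}
As $h^{4,0}=0$ and $h^{3,1}=1$, the Hodge structure $T(V)_\QQ$ is irreducible, and $\gamma$ is bijective. The integral transcendental classes in $H^2(P)$ come from $T(S)$. Thus $\gamma^{-1}T(V)=\gamma^tT(V)\subset T(S)$.

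Choose an integral lift $b$ of $w_2(P)$; on $T(S)$ it agrees with $\beta$ modulo $2$. Then $\zeta+\frac12\rho^*b$ is the Chern class of a topological line bundle $\Theta$. Multiplying by $\rho^*t$ and applying $\mathcal C_*$, we see that $\gamma(t)+\frac12(bt)h^2$ is integral.

It remains to show that $h^2$ is not divisible by $2$. Over a dense open subset of $\PP^2$, we have the line bundle $\cO(\mathcal C)$ on $P\times_{\PP^2}V$. Extend it to a coherent sheaf, tensor with $\Theta^{-1}$, and push forward to $V$ in topological K-theory. The result restricts to $\bigoplus\cO(f_i)$ on a general fibre. Its second Chern class therefore has intersection $3$ with $h^2$.
\end{proof}

\begin{lemma}\label{leray}
Let $V$ be a smooth projective fourfold of Picard number $2$. Let $f:V\to\PP^2$ be a fibration in sextic del Pezzo surfaces, with $-K_V$ relatively ample and with only finitely many non-integral fibres. Let $Z_i\to\PP^2$ be smooth projective models of the algebras $k_i$, and let $g_i$ be the genus of $Z_i$ over a general line $\ell$. Then:
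\begin{enumerate}[(i)]
\item the threefold $V_\ell=f^{-1}(\ell)$ satisfies $(-K_{V_\ell})^3=22-6g_2-4g_3$;
\item $T(V)_\QQ\simeq T(Z_2)_\QQ\oplus T(Z_3)_\QQ$ as Hodge structures;
\item $\alpha$ is unramified along every curve of $Z_3$ that is not contracted in $\PP^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The generic fibre has Picard number one, so the $Z_i$ are connected. Every vertical divisor is numerically a multiple of $h$, so it is the full preimage of a curve. By Bertini's theorem, $V_\ell\to\ell$ has relative Picard number one. Now (i) is \cite[Theorem~A]{Fu}. The classification of fibres in \cite[Theorem~D]{Fu} shows that all fibres over $\ell$ are rational surfaces. Hence resolutions of vertical divisors have $h^{2,0}=0$.

It follows that, for a small affine open set $U\subset\PP^2$, the surjection $H^4(V)\to W_4H^4(V_U)$ has algebraic kernel. The graded pieces of $H^4(V_U)$ are $H^0(U,R^4f_*\QQ)=\QQ$ and $H^2(U,R^2f_*\QQ)$. The local system $R^2f_*\QQ\oplus\QQ$ is the sum of the permutation local systems of $Z_2$ and $Z_3$. This gives (ii).

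Finally, $\alpha$ dies in the function field of $V\times_{\PP^2}Z_3$. Over the generic point of a non-contracted curve the fibre is geometrically integral. So pullback is injective on residues, which gives (iii).
\end{proof}

\section{A hypersurface of Hodge-special fourfolds and its rational members}\label{rat}
The geometric input is the following lemma, which is proved in Section~\ref{explicit}.

\begin{lemma}\label{three}
\leavevmode
\begin{enumerate}[(a)]
\item There is a family of ordinary GM fourfolds containing a quartic scroll whose periods dominate $\mathcal D_{16}$. Its very general member $X$ is birational to some $W(S,o,\beta)$, with $T(X)$ Hodge anti-isometric to $\Lambda_\beta$.
\item For a very general twisted quartic of odd type, $W(S,o,\beta)$ is rational.
\item For a very general twisted quartic of even isotropic type, there is another twisted quartic with $W(S^*,o^*,\beta^*)\sim W(S,o,\beta)$. There is also a Hodge isometry $\Lambda^*_{\beta^*}\simeq\Lambda_\beta$ under which $\Lambda^*\not\subset\Lambda^\vee$.
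\end{enumerate}
\end{lemma}

\begin{proposition}\label{all}
\leavevmode
\begin{enumerate}[(a)]
\item Let $X\in\GM_{16}$, and assume that $(K_{16}^\perp)^\vee$ has no Hodge vector of square $\frac14$, $1$, $2$ or $\frac94$. Then $X\sim W(S,o,\beta)$ for a twisted quartic with $T(S,\alpha)$ anti-isometric to $T(X)$.
\item Lemma~\ref{three}(b) holds for every twisted quartic of odd type.
\item Lemma~\ref{three}(c) holds for every twisted quartic of even isotropic type with $\alpha\neq0$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (a), place $X$ in a family with smooth irreducible base, along which $K_{16}$ stays algebraic and whose periods dominate $\mathcal D_{16}$. The very general member has the same period point as a fourfold from Lemma~\ref{three}(a), so it is birational to it. Apply Corollary~\ref{spread}. Condition \eqref{good} holds at $X$ because $\Lambda^\vee\subset\Lambda_\beta^\vee$.

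Part (b) follows from Proposition~\ref{spec}.

For (c), apply Corollary~\ref{spread} to the family of even isotropic twisted quartics, with $\mathcal T=\Lambda_\beta$. We must check \eqref{good} for $\Lambda^*$. As $\alpha\ne0$, the lattice $\Lambda$ is generated by $\Lambda_\beta$ and a transcendental vector. So every Hodge vector of $(\Lambda^*)^\vee\subset\Lambda_\beta^\vee$ lies in $\Lambda^\vee$, for which \eqref{good} holds.
\end{proof}

\begin{theorem}\label{main}
Every GM fourfold $X\in\GM_{16}$ satisfying \eqref{star} is rational. In particular, $X\in\GM_{16}$ is rational if $\mathcal A_X$ is equivalent to the derived category of a K3 surface, or if $X$ has an associated K3 surface.
\end{theorem}
\begin{proof}
Assume first that Proposition~\ref{all}(a) applies, so that $X\sim W(S,o,\beta)$. We may suppose $\alpha\ne0$. Let $b$ be an integral lift of $\beta$. The algebraic part of the twisted Mukai lattice of $S$ is generated by $(2,b,0)$, $\NS(S)$ and $(0,0,1)$. This lattice and $N(X)$ are complements of $T(S,\alpha)$ in even unimodular lattices of the same signature. They therefore lie in the same genus (see \cite{Ni}). Modulo $2$, the vector $(0,0,1)$ is isotropic and lies in the radical. So \eqref{star} implies that
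\[M=\FF_2\beta\oplus\NS(S)/2\subset H^2(S,\FF_2)\]
contains a hyperbolic plane.

We may replace $\beta$ by any element of $\beta+\NS(S)/2$ without changing $W(S,o,\beta)$. If one of these elements is odd, Proposition~\ref{all}(b) shows that $X$ is rational. Otherwise $H$ is orthogonal to $M$. By Lemma~\ref{span}, we can then choose $\beta$ even isotropic, with $\beta y=1$ for some $y\in\NS(S)$.

Let $(S^*,o^*,\beta^*)$ be given by Proposition~\ref{all}(c), and suppose $\alpha^*\ne0$. Then $\Lambda^*=\Lambda_\beta+\ZZ t$ with $t$ transcendental, and $t\in\Lambda_\beta^\vee\setminus\Lambda^\vee$. Thus $2t\in\Lambda$ defines the same linear form on $\Lambda/2$ as $\beta$. It is therefore congruent to $\beta$ or $\beta+H$ modulo $2$. This makes $2t\cdot y$ odd, whereas $t\cdot y=0$. Hence $\alpha^*=0$, and $X\sim W(S^*,o^*,\beta^*)$ is rational.

Now let $X$ be arbitrary. We may assume $X\notin\GM_{10}$. A nonzero Hodge vector $u\in(K_{16}^\perp)^\vee$ is the projection of a Hodge class $x$ with $|x\tau|\le2$. The discriminant $4u^2+(x\tau)^2$ is at least $12$ and is congruent to $0$, $2$ or $4$ modulo $8$. This forces $u^2\ge2$ and $u^2\ne\frac94$. So the first part of the proof applies unless $u^2=2$ and $x\tau=\pm2$ for some $u$. In that case the discriminant is $12$, and $N(X)$ contains a class $\nu_0$ projecting to $u$, with
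\[\nu_0^2=-2,\qquad\nu_0\lambda_1=\nu_0\lambda_2=1,\qquad\nu_0\tau=\pm2 .\]

If $N(X)$ has rank $4$, then $u$ generates the Hodge vectors, since it has minimal length. So $N(X)=\langle\lambda_1,\lambda_2,\tau,\nu_0\rangle$. Modulo $2$, this is the sum of the anisotropic plane $\langle\lambda_1,\nu_0\rangle$ and the totally isotropic radical $\langle\lambda_1+\lambda_2,\tau\rangle$. This contradicts \eqref{star}. The theorem is thus proved in rank $4$.

In higher rank, $\lambda_1$ lies outside the radical modulo $2$. By Lemma~\ref{span} there is $\nu\in N(X)$ with $4\mid\nu^2$ and $\nu\lambda_1$ odd. Deform $X$, keeping $\tau$ and $\nu$ algebraic. The very general deformation satisfies \eqref{star} and has $N$ of rank $4$, so it is rational. By Proposition~\ref{spec}, so is $X$.
\end{proof}

\begin{theorem}\label{families}
\leavevmode
\begin{enumerate}[(i)]
\item If $d$ is admissible or $d\equiv2\pmod 8$, every member of $\GM_{16}\cap\GM_d$ is rational.
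\item For every sufficiently large $d\equiv0,2,4\pmod 8$, the hypersurface $\GM_d$ contains a $22$-dimensional family of rational fourfolds.
\item For $8\mid d$, these families can be chosen pairwise distinct, and such that their very general members have no associated K3 surface.
\end{enumerate}
\end{theorem}
\begin{proof}
If $d\equiv2\pmod8$, some class in $N(X)$ pairs oddly with exactly one of $\lambda_1,\lambda_2$. Then \eqref{star} holds with $\nu=\lambda_1+\lambda_2$. So (i) follows from Theorem~\ref{main}.

Let $a,b,a',b'$ be a standard basis of $U^2\subset H_{\rm van}$. We may take $\tau=a+2b$. Choose $y\in H^4(X,\ZZ)$ orthogonal to $U^2$, with prescribed parities of $y\sigma'$ and $y\sigma''$. Put $x=y+b+a'+mb'$. For $m\gg0$, the lattice $K_{16}+\ZZ x$ is primitive and positive definite. The discriminant of $\langle\sigma',\sigma'',x\rangle$ is $8m$ plus a constant, so it takes all large values in the prescribed class modulo $8$.

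The condition that $x$ be a Hodge class defines a divisor in $\mathcal D_{16}$. At its very general point the lattice of Hodge classes is $K_{16}+\ZZ x$, so different values of $m$ give different divisors. By Lemma~\ref{three}(a), the image of the period map contains a dense Zariski open subset of $\mathcal D_{16}$. It therefore meets all but finitely many of these divisors, and their preimages have dimension $18+4$. Since $x\tau=1$, condition \eqref{star} holds with $\nu=\tau$. This proves (ii).

For $8\mid d$, take $y=0$. The Hodge classes of the very general member then form the orthogonal sum $\langle\sigma',\sigma''\rangle\oplus\langle\tau,x\rangle$, whose second summand is even. All its discriminants are divisible by $8$, so none is admissible.
\end{proof}

\section{Explicit constructions}\label{explicit}
We now prove Lemma~\ref{three}. Our fourfolds are relative linear sections of a fibration in $\PP^2\times\PP^2$; over a curve, such descriptions are studied in \cite{Fu}.

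\subsection{Pencils of skew-Hermitian forms}
Let $J=\CC^2$ and $\Pi=\PP(J)\times\PP(J)$. Let $\pi:\Pi\to\PP^2$ be the quotient by the involution $(s,t)\mapsto(t,s)$, which we denote by a bar. Put $w=s\wedge t$. Then $w^2=\delta$ defines the branch conic, which we identify with the diagonal $\Gamma\simeq\PP^1$.

For a vector bundle $\cU$ on $\Pi$, let $\cN$ be the bundle on $\PP^2$ of skew-Hermitian forms on $\pi_*\cU$. In a local frame these are the matrices $a+wb$, with $a$ skew and $b$ symmetric. Let $R^\circ\to\PP^2$ be the Weil restriction of the bundle of lines in $\cU$. Its points are the vectors $v=v'+wv''$ that vanish nowhere on a fibre of $\pi$, up to units.

The evaluation $\chi\mapsto\chi(v,v)/w$ embeds $R^\circ$ in a projective bundle, with coordinates $p=v'^2-\delta v''^2$ and $q=v'\wedge v''$. Let $R=R(\cU)$ be the closure and $\xi$ the tautological class. Sections of $\cN(j)$ give sections of $\xi+jh$. The boundary $R\setminus R^\circ$ lies over $\Gamma$, and consists of the points with $p=0$ and $q$ decomposable. Near it, $p$ is a symmetric tensor on the plane $q$, and $R$ has the equation
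\begin{equation}\label{bd}
\det p+\delta=0 .
\end{equation}
So $R$ is smooth, with Cohen--Macaulay fibres.

Suppose $\cU$ has rank $3$ and degree $-2$ on $\Gamma$. If $\mathcal M\subset\cU$ is the tautological line, then $\Nm\mathcal M^{-1}=\xi+h$. The relative tangent bundle of $R^\circ$ is $\pi_*\mathcal Hom(\mathcal M,\cU/\mathcal M)$, and taking determinants gives $-K_R=3\xi+2h$.

For $\varphi\in H^0(\cN)$ and $\psi\in H^0(\cN(1))$, put
\[V=\{\varphi=\psi=0\}\subset R,\qquad \Phi=w^{-1}\det(z\varphi+\psi)=\Phi_1z^3+\Phi_2z^2+\Phi_3z+\Phi_4 .\]
Here $\Phi_i$ is a form of degree $i$ on $\PP^2$. Thus $\Phi$ defines a quartic $S\subset\PP^3$ through $o=(0:0:0:1)$, and we define $Z$, $e$, $H$ as before. We call the pencil \emph{regular} if its nonzero members have rank at least $2$ at every point of $\Pi$, and the $\Phi_i$ have no common zero.

\begin{lemma}\label{pencil}
Assume that $\cN(1)$ is globally generated, that $\Phi_1=0$ is a line transverse to $\Gamma$, and that $\psi$ is general.
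\begin{enumerate}[(i)]
\item The pencil is regular and $S$ is smooth.
\item The fourfold $V$ is smooth of Picard number $2$. The class $\kappa=-K_V=\xi+h$ is free of base points, and all fibres of $V\to\PP^2$ are integral.
\item The generic fibre belongs to $(\CC(Z),\alpha)$, where $\alpha$ is the class of a smooth conic bundle $P\to Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $\Gamma$ we have $w^{-1}\det(a+wb)=b(k,k)$, where $k$ is the vector of Pfaffians of $a$. The hypothesis on $\Phi_1$ thus implies that $\varphi$ has rank at least $2$ everywhere. The forms of rank at most $1$ have codimension $4$ off $\Gamma$ and $3$ on $\Gamma$, so $z\varphi+\psi$ avoids them for general $\psi$. At a point of the line $\Phi_1=0$, the equations $\Phi_2=\Phi_4=0$ impose two conditions on $\psi$. Hence the pencil is regular. The function $w^{-1}\det$ is submersive at forms of rank at least $2$. So $S$ is smooth away from $o$ by generic smoothness, and at $o$ because $\Phi_1\neq0$.

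Over each point of $\Gamma$, the variety $V$ has one boundary point. There one can solve $\varphi=\psi=0$ for $q$, and \eqref{bd} shows that $V$ is smooth. Suppose $V$ is singular at $v\in R^\circ$. Then for some member $\chi$ of the pencil, the function $\chi(v,v)/w$ is singular at $v$. Differentiating along the fibre gives $v\in\ker\chi$. Extend $v$ to a local frame. Up to terms of second order, $w^{-1}\det\chi$ is a unit times $\chi(v,v)/w$. As $v$ is isotropic for the whole pencil, $Z$ is singular at the point $\chi$, a contradiction.

A fibre off $\Gamma$ lies in $\PP^2\times\PP^2$. It projects birationally to the first factor, with positive-dimensional fibres only over the kernels of the singular members. On $\Gamma$ the equations are affine linear in $v''$. They have a unique solution modulo $v'$ unless $v'$ is the kernel of the skew part of a member. In that case they are solvable only at a root of $\Phi$, and then the solutions form a line. So all fibres are irreducible and generically reduced, hence integral.

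The generic fibre has $k_2=\CC(\Pi)$ and $k_3=\CC(Z)$, and it is rational over $k_2$. It has Picard number one, so $V$ has Picard number $2$. On $Z\times_{\PP^2}\Pi$, the quotient $\mathcal H=\cU/\ker(z\varphi+\psi)$ is a bundle of rank $2$ with a nondegenerate skew-Hermitian form, with values in $\cO_Z(H)$. Its isotropic lines form a smooth conic bundle $P\to Z$. The map $v\mapsto v\bmod\ker$ identifies $P$ generically with the base of the pencil of conics.
\end{proof}

We let $\beta$ be the component of $w_2(P)$ in $H^2(S,\FF_2)$. Its type is constant in connected families. An isotropic line subbundle $\mathcal I\subset\mathcal H$ gives a section of $P$ with normal bundle $(\Nm\mathcal I)^{-1}(H)$. Hence, wherever $\mathcal I$ is defined,
\begin{equation}\label{w2}
w_2(P)\equiv c_1(\Nm\mathcal I)+H\pmod 2 .
\end{equation}

\begin{lemma}\label{dom}
Assume in addition that $H^2(\mathcal End\,\cU)=H^1(\cN)=H^1(\cN(1))=0$ and that $\cU|_\Gamma\simeq\cO\oplus\cO(-1)^2$. Then the small deformations of $(\cU,\varphi,\psi)$ give an open set of pointed quartics $(S,o)$, up to projective equivalence.
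\end{lemma}
\begin{proof}
We start with a local normal form, in the manner of Kostant's section:
\[M(w)=\begin{pmatrix}w(\Phi_3z+\Phi_4)&0&z\\0&w(\Phi_1z+\Phi_2)&1\\-z&-1&0\end{pmatrix},\qquad\det M(w)=w\Phi .\]
Over a point of $\PP^2$, the regular pencils with given $\Phi$ form one orbit of the Weil restriction of $\mathrm{SL}_3$, with stabilizer of dimension $2$. Off $\Gamma$, this is the theory of regular matrices. On $\Gamma$, the group $\mathrm{SL}_3$ is transitive on pairs of independent skew forms $(a_1,a_2)$, with stabilizer of dimension $2$. An element $1+wg$ translates $(b_1,b_2)\in\CC^{12}$ by twice the symmetric parts of $(a_1g,a_2g)$, which vanish only for scalar $g$. So $\mathfrak{sl}_3$ acts simply transitively on the fibres of the linear surjection $(b_1,b_2)\mapsto\Phi$.

It follows that every family of regular pencils is locally analytically of the form $M(w)$, in some frame $v_1,v_2,v_3$. It also follows that there is an exact sequence of vector bundles
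\begin{equation}\label{seq}
0\to\mathfrak t\to\pi_*\mathcal End_0\,\cU\to\cN\oplus\cN(1)\xrightarrow{d\Phi}\bigoplus_{i=1}^4\cO(i)\to0 .
\end{equation}
The stabilizer of the pencil in $\pi_*\mathcal End\,\cU$ is $\hat{\mathfrak t}=\mathfrak t\oplus\cO(-1)w$. It contains the twisted endomorphisms $w$, $\mathrm{adj}(\varphi)\psi$ and $\mathrm{adj}(\psi)\varphi$. These send $v_3$ to $wv_3$, $v_2$ and $v_1$, so they form a basis. Thus $\mathfrak t\simeq\cO(-3)\oplus\cO(-4)$.

On $\Gamma$, the kernels of $\varphi$ and $\psi$ span the subbundle $\mathcal K=\langle v_1,v_2\rangle\simeq\cO(-2)\oplus\cO(-4)$, with quotient $\cO(4)$. Modulo $w$, the elements of $\hat{\mathfrak t}$ kill $\mathcal K$ and take values in $\mathcal K$.

By the vanishing hypotheses, the deformations of $(\cU,\varphi,\psi)$ with fixed determinant are unobstructed. By \eqref{seq} they have dimension $34-h^2(\mathfrak t)=30$, and $d\Phi$ is injective on them because $H^1(\mathfrak t)=0$. Now let $\delta$ vary as well, which amounts to changing coordinates on $\PP^2$. We get a smooth space of dimension $36$, mapping to the $34$-dimensional space of forms $\Phi$. It suffices to show that the kernel of the differential has dimension at most $2$. An element of this kernel is determined by its component $\dot\delta\in H^0(\cO_{\PP^2}(2))$.

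Consider such a first-order deformation $\cU_\epsilon$, with $w_\epsilon^2=\delta+\epsilon\dot\delta$ and $\Phi$ constant. On an open cover $(U_i)$, choose frames in which the pencil is $M(w_\epsilon)$. Off $\Gamma$, trivialize the deformation of $\Pi$ by $w_\epsilon=\mu w$, where $\mu=1+\epsilon\dot\delta/2\delta$. The matrix $d=\mathrm{diag}(1,1,\mu)$ satisfies
\[d\,M(\mu w)\,d=\mu M(w).\]
So $d$ defines isomorphisms $\phi_i:\cU[\epsilon]\to\cU_\epsilon$ over $U_i\setminus\Gamma$, and $\phi_i^{-1}\phi_j=1+\epsilon\theta_{ij}$ preserves the pencil. Let $p_i$ be the projector $\mathrm{diag}(0,0,1)$ in the $i$-th frame. Substituting $\mu w$ for $w_\epsilon$ in the transition matrices only adds multiples of $w/\delta$ to $\theta_{ij}$. Hence $\delta\theta_{ij}$ is a regular cocycle with values in $\hat{\mathfrak t}(2)$, and
\[\delta\theta_{ij}\equiv\tfrac12\dot\delta\,(p_j-p_i)\pmod w .\]
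As $H^1(\hat{\mathfrak t}(2))=0$, we can write $\delta\theta_{ij}=\eta_j-\eta_i$. On $\Gamma$, the maps $\dot\delta p_i-2\eta_i$ then glue to a section of $\mathcal Hom(\cU/\mathcal K,\cU)\otimes\cO_\Gamma(4)=\cU|_\Gamma$. Its image in $\cO_\Gamma(4)$ is $\dot\delta|_\Gamma$. Since $h^0(\cU|_\Gamma)=1$, the possible $\dot\delta$ form a space of dimension at most $2$.
\end{proof}

We shall use the bundles
\[\cU_1=\cO\oplus\cO(-1,0)^2,\quad\cU_2=\cO\oplus\cO(-1,0)\oplus\cO(0,-1),\quad\cU_3=\cO(0,-2)\oplus\cO(-1,1)^2 .\]
For $\cU=\bigoplus\mathcal L_i^{-1}$ one has
\[\cN=\bigoplus_i\cO(\deg\mathcal L_i|_\Gamma-1)\oplus\bigoplus_{i<j}\pi_*(\mathcal L_i\otimes\overline{\mathcal L}_j).\]
So in all three cases $\cN(1)$ is globally generated, and the vanishing hypotheses of Lemma~\ref{dom} hold. The values of $h^0(\cN)$ are $10$, $9$ and $4$. A general $\varphi$ satisfies the hypothesis on $\Phi_1$. Indeed, for $\cU_1$ and $\cU_2$ we may take first row $(0,1,t)$ or $(0,1,s)$ and lower block $\mathrm{diag}(w,w)$, which gives $\Phi_1=1+st$. For $\cU_3$ the form $\varphi$ is block diagonal, and $\Phi_1$ is arbitrary. In particular, Lemma~\ref{dom} applies to the rigid bundles $\cU_1$ and $\cU_2$.

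\subsection{Gushel--Mukai fourfolds containing a quartic scroll}
\begin{proof}[Proof of Lemma~\ref{three}(a)]
Embed $\cU_1$ in the trivial bundle with fibre $\CC^5=\CC\oplus(\CC^2\otimes J)$, by $v=(x_0,r\otimes s)$. These vectors sweep out a quadric cone, which a general line meets twice. So $v\mapsto v\wedge\bar v$ is a birational map from $R$ to $\GG(1,4)$. The Pl\"ucker coordinates are
\[m=x_0\,\bar r\otimes t-\bar x_0\,r\otimes s,\qquad n=(r\wedge\bar r)\,st\in S^2J,\qquad y=w\,r\bar r\in S^2\CC^2 .\]
They form a basis of $H^0(\cN)$, and the map to $\PP^2$ is given by $n$. The space $H^0(\cN(1))$ is spanned by their multiples and by $wx_0\bar x_0$. After multiplication by $r\wedge\bar r$, it becomes the span of $\det m$ and the quadrics in the ideal $(n)$.

On $\GG(1,4)$, these quadrics cut out the locus where $n=0$ and the $2\times4$ matrix $(m\,|\,y)$ has rank one. This is the smooth scroll $S(1,1,2)$ of lines in the planes $\PP(\CC\oplus r\otimes J)$. The general hyperplane $\varphi$ meets it in a smooth quartic scroll $\Sigma$. Hence $V$ is birational to a general quadric section $X$ through $\Sigma$ of the smooth fivefold $\GG(1,4)\cap\{\varphi=0\}$. As $\Sigma$ is cut out by quadrics and has dimension less than its codimension, $X$ is smooth.

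We have $[\Sigma]=2\sigma_{3,1}+2\sigma_{2,2}$. The double point formula of \cite[Section~7]{DIM} gives $\Sigma^2=6+8-12+16-12=6$. So $\langle\sigma',\sigma'',\Sigma\rangle$ has discriminant $16$. It is primitive, because discriminant $4$ does not occur.

The Pl\"ucker coordinates embed the generic fibre of $V$ anticanonically, so this surface is also the generic fibre of $\mathrm{Bl}_\Sigma X\to\PP^2$. By Lemma~\ref{dom}, a very general pencil gives a very general quartic. Proposition~\ref{hodge} then identifies $T(X)$ with $\Lambda_\beta$, up to sign. In particular the periods of $X$ depend on $19$ parameters, so they dominate $\mathcal D_{16}$.
\end{proof}

The discriminant group of $K_{16}$ is not cyclic, so $\beta H$ is even for $\cU_1$.

\subsection{The odd type}
\begin{proof}[Proof of Lemma~\ref{three}(b)]
Embed $\cU_2$ in the trivial bundle with fibre $\CC\oplus J\oplus J$, by $v=(x_0,x_1s,x_2t)$. A general plane $v\wedge\bar v$ projects to the graph of an endomorphism of $J$ which exchanges $s$ and $t$, and so is traceless. Thus $R$ maps rationally to a smooth hyperplane section $Y$ of $\GG(1,4)$.

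Conversely, a general point of $Y$ defines an involution of $\PP(J)$, and each of its orbits $\{s,t\}$ gives one point of the fibre. So a general fibre maps isomorphically to a line in $\PP^2$, and the Pl\"ucker coordinates have no common zero on it. The class $\xi+h$ has degree one on this fibre, and $H^0(\cN)=H^0(\cO_Y(1))$. Hence $V$ is birational to a general hyperplane section of $Y$. This is a quintic del Pezzo fourfold, which is rational.

By Lemma~\ref{dom}, it remains to show that $\beta H=w_2(P)h+w_2(P)e$ is odd. We compare with $\cU_1$. The bundles $\cU_1$ and $\cU_2$ are isomorphic over a general line of $\PP^2$, and the regular pencils over that line form a connected family. So $w_2(P)h$ is the same for both.

Over $e$, the member of the pencil is $\varphi$, and the generator $v_0$ of the summand $\cO$ is isotropic. By \eqref{w2}, the number $w_2(P)e$ is the parity of the number of zeros of $\varphi(\,\cdot\,,v_0)$ on $\pi^{-1}\{\Phi_1=0\}$. For $\cU_1$, this covector consists of two general linear forms in the same variable, and has no zero. For $\cU_2$, it consists of a general linear form in $s$ and one in $t$. It has exactly one simple zero in $\Pi$, which lies off $\Gamma$ and hence on $\Phi_1=0$. So the parities differ, and $\beta$ is odd for $\cU_2$.
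\end{proof}

\subsection{The even isotropic type, and a flop}
Let $\widetilde{\cU}=\cO^3\oplus\cO(-1,1)^2$, with coordinates $(x,u)$. The vectors $t\otimes x+s\otimes u$ embed $\widetilde\cU(0,-1)$ in the trivial bundle with fibre $\CC^{10}=J\otimes(\CC^3\oplus\CC^2)$. Choose a general linear map $\lambda:\CC^{10}\to\CC^2$, and put
\[\cU=\ker\big(\lambda:\widetilde\cU\to\cO(0,1)^2\big).\]
The block $\cO^3\to\cO(0,1)^2$ is surjective, with kernel $\cO(0,-2)$. As the other block varies, we get all extensions of $\cO(-1,1)^2$ by $\cO(0,-2)$. These form a complete family of deformations of $\cU_3$, since $H^1(\mathcal End\,\cU_3)=H^1(\cO(1,-3))^2$.

The restriction $H^1(\cO(1,-3))\to H^1(\cO_\Gamma(-2))$ is surjective, so $\cU|_\Gamma\simeq\cO\oplus\cO(-1)^2$. By semicontinuity, Lemmas~\ref{pencil} and~\ref{dom} apply to $\cU$. The space $H^0(\cN)$ is spanned by $u\wedge\bar u$ and the three components of $x\wedge\bar x$. Thus $\varphi=u\wedge\bar u+c(x\wedge\bar x)$ for a general linear form $c$.

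\begin{lemma}\label{type}
For this family, $\beta$ is even isotropic.
\end{lemma}
\begin{proof}
We compute $\beta$ for a general pencil on $\cU_3$, which lies in the same connected family. After translating $z$, rescaling, and choosing a basis $v_1,v_2$ of the summand $\cO(-1,1)^2$, the pencil is
\[\begin{pmatrix}0&z+w&p_1\\w-z&0&p_2\\-\bar p_1&-\bar p_2&*\end{pmatrix}.\]
Here $p_1,p_2$ are general binary quartics on one factor of $\Pi$. The vector $v_1$ is isotropic. Its image in $\mathcal H$ vanishes on the reduced curve $z-w=\bar p_1=0$. This curve maps onto four disjoint lines of $S$, lying on the quadric $z^2=\delta$. Let $b$ be their sum. Applying \eqref{w2} away from a finite set gives $\beta\equiv b+H$.

We have $bH=4$ and $b^2=-8$, so it remains to show that $\beta\ne0,H$. As $(b+H)^2=4$, the class $b+H$ is not divisible by $2$. If $b/2$ were integral, it would be an effective class of degree $2$ meeting each of the four lines negatively. This is impossible.
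\end{proof}

\begin{lemma}\label{flop}
The net $x\wedge\bar x$ defines a morphism $f':V^+\to\PP^2$ on a smooth flop $V^+$ of $V$ along a ruled surface. This morphism satisfies the hypotheses of Lemma~\ref{leray}, and $(-K_{V^+_\ell})^3=10$. If $h'$ is the class defining $f'$, then $h^2h'^2=2$ on the common blow-up of $V$ and $V^+$.
\end{lemma}
\begin{proof}
\emph{The base scheme.} Let $\mathcal T\subset R(\widetilde\cU)$ be defined by $x\wedge\bar x=u\wedge\bar u=0$. The base scheme of the net on $V$ is $\Sigma=\mathcal T\cap R(\cU)\cap\{\psi=0\}$. Away from the boundary, $\mathcal T$ has the equations $x'\wedge x''=u'\wedge u''=0$. So it is smooth of dimension $7$ where $(x',x'')\ne0$ and $(u',u'')\neq0$. Its boundary has dimension $4$.

A point of $R(\widetilde\cU)$ spans a $2$-dimensional subspace $\Xi\subset\CC^{10}$. This defines a morphism to the Grassmannian, with Pl\"ucker class $\xi+h$, and $R(\cU)$ is given by $\lambda|_\Xi=0$. A general $\lambda$ kills no subspace $J\otimes x$ or $J\otimes u$. By the theorems of Kleiman and Bertini, $\Sigma$ is therefore a smooth surface.

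The variety $\mathcal T$ is the union of the fourfolds $R(\cO x\oplus\cO(-1,1)u)$, for $(x,u)\in\PP^2\times\PP^1$. For this bundle of rank $2$ we have $\cN(1)=\cO^2\oplus\cO^3/\cO(-1)$. So each such fourfold is the divisor
\[\{\langle g,m\rangle=0\}\subset\PP^2\times Q^3 .\]
Here $g\in\PP^2$, the quadric $Q^3$ is the closure of the set of graphs $\Xi\subset Jx\oplus Ju$ of traceless maps, and $m\in S^2J$ is the middle Pl\"ucker coordinate. The fibres over $Q^3$ are lines, except over the two points $Jx$ and $Ju$. Hence $\mathcal T\cap R(\cU)$ is a $\PP^1$-bundle over the smooth surface
\[B=\{(x,u,\Xi):\Xi\in Q^3,\ \lambda|_\Xi=0\},\]
and $\xi+h$ is the pullback of an ample class on $B$.

For all but finitely many $(x,u)$, the map $\lambda:Jx\oplus Ju\to\CC^2$ is surjective. Its kernel lies in $Q^3$ when a bilinear form of rank $2$ in $(x,u)$ vanishes. So $B$ is irreducible and birational to the $x$-plane. Over a general line of this plane, both $x$ and $u$ have degree one, so $\Xi^\vee$ has degree $4$. Consequently $\Sigma$ is a $\PP^1$-bundle over a smooth irreducible curve $C\subset B$, and $x$ has degree $4$ on $C$.

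\emph{The flop.} A ruling of $\Sigma$ has degrees $\kappa=0$, $h=1$ and $\xi=-1$. The bundle $N_\Sigma^\vee(\xi)$ is globally generated and has degree zero on it. So $N_\Sigma$ restricts to $\cO(-1)^2$. Let $E$ be the exceptional divisor of $\widehat V=\mathrm{Bl}_\Sigma V$, and put $h'=\xi-E$. We can contract $E$ along its other ruling, to a smooth fourfold $V^+$ on which $h'$ defines $f'$.

A curve in $V$ with $\kappa=0$ has $\xi<0$, so it lies in $\Sigma$ and is a ruling. It follows that $\kappa+h'$ is ample on $V^+$. Thus $V^+$ is projective of Picard number $2$, and $-K_{V^+}=\kappa$ is $f'$-ample.

On a general fibre of $V\to\PP^2$, the base scheme is cut out by two conics in the diagonal of $\PP^2\times\PP^2$. Hence $h^2h'^2=6-4=2$. As $-K_{\widehat V}=h+h'$, a general fibre of $h'$ on $\widehat V$ has $-K=h$ and $K^2=2$. It is connected, since a component mapping birationally to $\PP^2$ would have $Kh=-3$.

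The target of $f'$ is the plane of lines $L$ in the $x$-plane. The fibre over a general $L$ meets $E$ in the four rulings with $x\in L$. These are disjoint $(-1)$-curves, and they are contracted in $V^+$. So the general fibre of $f'$ is a sextic del Pezzo surface.

Since $\kappa=h+h'+E$ and $\kappa^2E$ is numerically trivial, we have
\[\kappa^3h'=6+\kappa^2hh'=\kappa^3h .\]
So $(-K_{V_\ell^+})^3=\kappa^3h'-18$ equals the corresponding number for the first fibration. There $(g_2,g_3)=(0,3)$, so this number is $10$ by Lemma~\ref{leray}(i).

\emph{Integrality of the fibres.} Along $\Gamma$, the kernel of $\varphi$ traces a nondegenerate curve in the $x$-plane: this is an open condition, and for $c=0$ the curve is a smooth conic. Hence, for \emph{every} line $L$, the form $\varphi$ is generically nondegenerate on $\{x\in L\}\subset\cU$. Its isotropic lines form a smooth conic over $\CC(\PP^2)$. The closure is an integral threefold $M_L\subset R$, on which $\xi+h$ is big and free of base points.

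The base curve of a general pencil of sections $\psi$ on $M_L$ is irreducible and generically smooth. Every component of a member on which $\xi+h$ is big contains this curve. So each member has exactly one such component, and it has multiplicity one. The sections $\psi$ for which this fails thus lie in codimension at least $2$. For our general $\psi$, it fails for only finitely many $L$.

As $V^+$ has Picard number $2$, the preimage under $f'$ of any irreducible curve is irreducible. So the components of the fibre over a general point $L$ of this curve are permuted transitively. The map $\widehat V\to\PP^2\times\PP^2$ is surjective, and $E$ is irreducible and dominates the second factor. Hence all these components dominate the first factor, and they are components of $M_L\cap\{\psi=0\}$ on which $\xi+h$ is big. Therefore this fibre is integral.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{three}(c)]
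By Lemmas~\ref{dom} and~\ref{type}, a very general $V$ as above represents $W(S,o,\beta)$ for a very general twisted quartic of even isotropic type. Lemma~\ref{leray}(ii) gives $h^{3,1}(V)=1$. By Proposition~\ref{hodge}, the lattice $T=T(V)=T(\widehat V)=T(V^+)$ is anti-isometric to $\Lambda_\beta$. It has rank $21$ and discriminant $16$.

Let $Z_2,Z_3$ be the covers attached to $f'$. By Lemmas~\ref{leray}(i) and~\ref{flop}, the pair $(g_2,g_3)$ is $(2,0)$ or $(0,3)$. The cover of genus zero is ruled. By Lemma~\ref{leray}(ii), the other one has $p_g=1$ and transcendental rank $21$.

In the first case, $Z_2$ is birational to a double plane branched along a sextic. This must be a K3 surface of Picard number one, so $T(Z_2)$ has discriminant $2$. The cubic classes satisfy $c^2=c'^2=1$ and $cc'=2$. Using them in place of the $f_i$, the proof of \eqref{adj} gives an anti-isometry $T(Z_2)_\QQ\simeq T_\QQ$. This is impossible, because $16/2$ is not a square.

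So $g_3=3$, and on $Z_3$ we have $h'^2=3$ and $Kh'=1$. An irregular minimal surface with $p_g=1$ has $b_2\le14$, so $Z_3$ is regular and $h^0(K+h')=4$. A general curve in the net $h'$ has genus $3$ and a base point free $g^1_3$, so it is not hyperelliptic. The system $|K+h'|$ therefore embeds it as a plane quartic. It follows that $|K+h'|$ maps $Z_3$ birationally onto a normal quartic surface $S^*$, and the cover is the projection from a smooth point $o^*$. As $p_g=1$, the singularities of $S^*$ are du Val. As the transcendental rank is $21$, the surface $S^*$ is smooth and contains no line.

By Lemma~\ref{leray}(iii), the class $\alpha^*$ of $f'$ is unramified. Choose a lift $\beta^*$. The generic fibre of $f'$ has a zero-cycle of degree $h^2h'^2=2$, so $V^+$ represents $W(S^*,o^*,\beta^*)$.

Apply Proposition~\ref{hodge} to both fibrations of $\widehat V$. It gives $T(S^*,\alpha^*)\simeq\Lambda_\beta$, so $\alpha^*\ne0$ and $\Lambda^*_{\beta^*}\simeq\Lambda_\beta$. For $t\in\Lambda\setminus\Lambda_\beta$ and $t^*\in\Lambda^*\setminus\Lambda^*_{\beta^*}$, the classes $\gamma(t)+\frac12h^2$ and $\gamma^*(t^*)+\frac12h'^2$ are integral. Their product is $\gamma(t)\gamma^*(t^*)+\frac12$. So $t\cdot t^*$ is not an integer, that is, $\Lambda^*\not\subset\Lambda^\vee$.
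\end{proof}

\begin{thebibliography}{AHTVA}
\bibitem[AHTVA]{AHTVA} N. Addington, B. Hassett, Yu. Tschinkel, A. V\'arilly-Alvarado, \emph{Cubic fourfolds fibered in sextic del Pezzo surfaces}, Amer. J. Math. 141 (2019).
\bibitem[BMP]{BMP} V. Benedetti, L. Manivel, N. Perrin, \emph{Quantum cohomology and irrationality of Gushel--Mukai fourfolds}, arXiv:2603.17487.
\bibitem[Bl]{Bl} M. Blunk, \emph{Del Pezzo surfaces of degree 6 over an arbitrary field}, J. Algebra 323 (2010).
\bibitem[De]{De} O. Debarre, \emph{Gushel--Mukai varieties}, arXiv:2001.03485.
\bibitem[DIM]{DIM} O. Debarre, A. Iliev, L. Manivel, \emph{Special prime Fano fourfolds of degree 10 and index 2}, in Recent Advances in Algebraic Geometry, Cambridge Univ. Press, 2015.
\bibitem[DK1]{DK1} O. Debarre, A. Kuznetsov, \emph{Gushel--Mukai varieties: classification and birationalities}, Algebr. Geom. 5 (2018).
\bibitem[DK2]{DK2} O. Debarre, A. Kuznetsov, \emph{Gushel--Mukai varieties: linear spaces and periods}, Kyoto J. Math. 59 (2019).
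\bibitem[dJ]{dJ} A. J. de Jong, \emph{The period-index problem for the Brauer group of an algebraic surface}, Duke Math. J. 123 (2004).
\bibitem[Fa]{Fa} A. Fay, \emph{Hasse obstructions to rationality for special fourfolds}, arXiv:2609.06759.
\bibitem[Fu]{Fu} T. Fukuoka, \emph{Relative linear extensions of sextic del Pezzo fibrations}, arXiv:1803.01264.
\bibitem[GvG]{GvG} F. Galluzzi, B. van Geemen, \emph{Some families of birational cubic and Verra fourfolds}, arXiv:2611.15908.
\bibitem[vG]{vG} B. van Geemen, \emph{Some remarks on Brauer groups of K3 surfaces}, Adv. Math. 197 (2005).
\bibitem[Gu]{Gu} J. Gu\'er\'e, \emph{Integral Hodge structures and atoms of fourfolds}, arXiv:2610.40811.
\bibitem[Ha]{Ha} B. Hassett, \emph{Cubic fourfolds of discriminant 24 and rationality}, arXiv:2411.04222.
\bibitem[HS]{HS} M. Hoff, G. Staglian\`o, \emph{New examples of rational Gushel--Mukai fourfolds}, Math. Z. 296 (2020).
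\bibitem[JMM]{JMM} A. Jacovskis, R. Meinsma, R. Moschetti, \emph{The Verra involution on special cubic fourfolds}, arXiv:2610.32952.
\bibitem[KT]{KT} M. Kontsevich, Yu. Tschinkel, \emph{Specialization of birational types}, Invent. Math. 217 (2019).
\bibitem[KY]{KY} E. Kurz, E. Yasinsky, \emph{Birational geometry of sextic del Pezzo surfaces}, arXiv:2507.21737.
\bibitem[KP]{KP} A. Kuznetsov, A. Perry, \emph{Derived categories of Gushel--Mukai varieties}, Compos. Math. 154 (2018).
\bibitem[Ni]{Ni} V. Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. 14 (1980).
\bibitem[OAI]{OAI} OpenAI, \emph{Irrational cubic fourfolds with geometric K3 categories}, preprint, 2026, github.com/openai/math.
\bibitem[PPZ]{PPZ} A. Perry, L. Pertusi, X. Zhao, \emph{Stability conditions and moduli spaces for Kuznetsov components of Gushel--Mukai varieties}, Geom. Topol. 26 (2022).
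\bibitem[Pe]{Pe} L. Pertusi, \emph{On the double EPW sextic associated to a Gushel--Mukai fourfold}, J. London Math. Soc. 100 (2019).
\bibitem[Si]{Si} S. K. Singh, \emph{Rationality of cubic fourfolds containing a plane}, arXiv:2611.39155.
\bibitem[St1]{St1} G. Staglian\`o, \emph{Some new rational Gushel fourfolds}, arXiv:2003.07809.
\bibitem[St2]{St2} G. Staglian\`o, \emph{Explicit computations with cubic fourfolds, Gushel--Mukai fourfolds, and their associated K3 surfaces}, arXiv:2204.11518.
\end{thebibliography}

\end{document}
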